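\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{introthm}[subsection]{Theorem}
\newtheorem{introconj}[subsection]{Conjecture}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\rE}{\mathrm E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sw}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DA}{\mathrm{DA}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Strongly compatible systems associated to smooth projective varieties]{Strongly compatible systems associated to\\ smooth projective varieties}
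\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective variety over a number field, and $\bG$ its motivic Galois group in the sense of Andr\'e. We prove that, at all but finitely many places, the conjugacy class of Frobenius in $\bG$ is rational and independent of $\ell$, as conjectured by Serre. At the remaining places we show that the weight-monodromy conjecture implies the same for the whole $\bG$-valued Weil--Deligne representation, whatever the type of reduction. We also prove two unconditional results at places of bad reduction. This carries work of Kisin and Zhou on abelian varieties over to arbitrary motives.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a number field $\rE\subset\C$ and a smooth projective $\rE$-scheme $X$ of pure dimension. A cohomology class is \emph{motivated} if it can be built from algebraic cycles on auxiliary varieties and the inverses of the hard Lefschetz isomorphisms. Andr\'e's \emph{motivic Galois group} $\bG$ of $X$ is the stabilizer, in Betti cohomology, of the Galois invariant motivated classes on the powers of $X$ \cite{An1}. It is a reductive group over $\Q$, possibly disconnected, and the Galois action on $\ell$-adic cohomology is a homomorphism
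$$\rho_\ell:\mathrm{Gal}(\bar\rE/\rE)\to\bG(\Q_\ell).$$

Let $v$ be a place of $\rE$ of residue characteristic $p$. A prime $\ell\ne p$ and an isomorphism $\iota:\bar\Q_\ell\cong\C$ give a Weil--Deligne representation of $\rE_v$ with values in $\bG_\C$. We say that $(\rho_\ell)$ is \emph{compatible at $v$} if the $\bG(\C)$-conjugacy class of its Frobenius semisimplification depends on neither $\ell$ nor $\iota$. Independence of $\iota$ means that the class is defined over $\Q$. At a place of good reduction, compatibility says that the image of $\rho_\ell(\mathrm{Frob}_v)$ in $\operatorname{Spec}\Q[\bG]^{\bG}$ is a rational point independent of $\ell$. The following goes back to Serre \cite[12.6]{Se} and Fontaine \cite{Fo}.

\begin{introconj}\label{conj}
The system $(\rho_\ell)$ is compatible at every finite place.
\end{introconj}

If all Hodge classes on the powers of $X$ are motivated, as the Hodge conjecture predicts, then $\bG$ becomes the Mumford--Tate group after a finite extension of $\rE$. One then obtains the conjecture in the form given by Kisin and Zhou \cite[Conjecture 1.1]{KZ2}, with Frobenius semisimplification understood. Our main result holds for every $X$.

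\begin{introthm}\label{main}
\begin{enumerate}
\item The system $(\rho_\ell)$ is compatible at all but finitely many places.
\item Let $v\mid p$ be any finite place. If the weight-monodromy conjecture holds for smooth projective varieties over the finite extensions of $\rE_v$ and all $\ell\ne p$, then $(\rho_\ell)$ is compatible at $v$.
\end{enumerate}
\end{introthm}

Thus Conjecture \ref{conj} follows from the weight-monodromy conjecture. Part (2) needs no semistability hypothesis and no extension of $\rE$. We also have two unconditional results at places of bad reduction. The first contains Theorem \ref{main}(1).

\begin{introthm}\label{families}
Let $S$ be a smooth geometrically connected variety over $\rE$, let $\mathcal X\to S$ be smooth and projective of pure relative dimension, and let $\bG$ be the motivic Galois group of the generic fibre. There is an integer $M\ge1$ with the following property. For every finite extension $\rE'/\rE$ and every $s\in S(\rE')$, the $\bG$-valued system attached to $\mathcal X_s$ is compatible at each place $v\nmid M$ of $\rE'$ at which inertia acts unipotently for one $\ell$ prime to $v$.
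\end{introthm}

For the second, let $\bG^{\mathrm{alg}}\supset\bG$ be the group defined by algebraic classes in place of motivated ones.

\begin{introthm}\label{algebraic}
Suppose that $X$ satisfies the Lefschetz standard conjecture, and that $X$ itself satisfies the weight-monodromy conjecture at $v$ for all $\ell\neq p$. Then $(\rho_\ell)$ is compatible at $v$ as a $\bG^{\mathrm{alg}}$-valued system. This holds at every finite place if $X$ is a product of curves, surfaces, abelian varieties and smooth complete intersections in projective space.
\end{introthm}

For abelian varieties, Kisin and Zhou proved Conjecture \ref{conj} at places of good and of semistable reduction \cite{KZ1,KZ2}. Ito and Zou \cite{IZ} deduced a version for hyper-K\"ahler varieties. The case of good reduction also follows from Milne's rationality conjecture, proved in \cite{OAI}; see \cite{Mi}. Klevdal and Patrikis \cite{KP} treat the adjoint canonical local systems on Shimura varieties. These arguments all use Shimura varieties. For general $X$, T.~Saito \cite{TS} proved that the alternating trace of one Weil group element composed with an \emph{algebraic} correspondence is independent of $\ell$. A motivated correspondence is not known to become algebraic modulo $p$ (cf.\ \cite{An2}). As far as we know, even the rationality of the Frobenius polynomials of a general Andr\'e motive was open.

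We do not prove Conjecture \ref{conj} unconditionally at the finitely many places left out by Theorem \ref{main}(1), and we do not treat $\ell=p$. In particular our results do not contain those of \cite{KZ2}.

We now describe the proof. The value of an invariant function on Frobenius is an intersection number of motivated classes in characteristic $p$. Such a \emph{motivated number} is an element of $\prod_{\ell\ne p}\Q_\ell$, and the problem is to relate its components.

\begin{introthm}\label{introvanish}
A motivated number over $\bar\F_p$ which vanishes at a set of primes $\ell$ of positive upper density vanishes at every $\ell\ne p$.
\end{introthm}

It follows that a motivated number which is algebraic over $\Q$ is rational, and the numbers we need are algebraic by invariant theory. The link between different primes comes from quadratic forms. A spinor norm argument shows that the discriminant of the vanishing cohomology of a Lefschetz pencil is represented by one rational number for all $\ell$. We apply this to hypersurfaces containing a chosen collection of subvarieties. This puts a given motivated number into a discriminant, together with two parameters that can be chosen freely at any finite set of primes.

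At a place of bad reduction there is a further difficulty, noted in \cite[\S4.1]{KZ2}: a $\bG$-valued representation need not be determined by its images in general linear groups. We therefore use invariants of tuples of Weil group elements, as V.~Lafforgue does \cite{La}. We evaluate them on the nearby motive, in the spirit of \cite{Sch2}. The weight-monodromy conjecture is used to show that a motivated class has a motivated specialization, and to determine the monodromy operator.

The paper is organized as follows. Theorem \ref{introvanish} is proved in \S2. In \S3 we study specialization at places of bad reduction. The group theory is in \S4, and the theorems above are deduced in \S5.

\section{Motivated classes in characteristic $p$}

In this section $k=\bar\F_p$, and varieties are smooth, projective and connected over $k$.

\subsection{Motivated numbers}

\subsubsection{} Put $\Omega=\prod_{\ell\ne p}\Q_\ell$ and $H^*(Y)=\prod_{\ell\neq p}H^*(Y,\Q_\ell)$. We fix generators of the $\Z_\ell(1)$ and omit Tate twists when no Galois group acts. A class is \emph{algebraic} if its components are the classes of a single cycle with $\Q$-coefficients. We write $\langle\ ,\ \rangle$ for the intersection pairing.

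Let $L$ be an ample class on $Y$ and $n=\dim Y$. By hard Lefschetz \cite[4.1.1]{De2}, $\SL_2$ acts on $H^*(Y)$ with raising operator $L$, and $H^i(Y)$ has weight $i-n$. Let $\sw=\sw_Y$ be the action of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Products carry the sum of the polarizations, so $\sw_{Y\times Y'}=\sw_Y\otimes\sw_{Y'}$. We write $L^{-j}:H^{n+j}(Y)\to H^{n-j}(Y)$ for the inverse of $L^j$.

A class in $H^*(X)$ is \emph{motivated} if it is a finite sum of classes $\Gamma_*\sw_Y(a)$, with $a$ algebraic on a polarized variety $Y$ and $\Gamma$ algebraic on $Y\times X$. This is Andr\'e's notion, taken for all $\ell$ at once. The motivated classes on a point are the \emph{motivated numbers}. They form a subring $\cR\subset\Omega$. Put
$$\cR'=\{f/g: f\in\cR,\ g\in\cR\cap\Omega^\times\}\subset\Omega.$$

\begin{lemma}\label{formal}
\begin{enumerate}
\item Algebraic classes are motivated. Motivated classes are stable under products and under motivated correspondences.
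\item The operators $\sw^{\pm1}$ and $L^{-j}$ are motivated correspondences.
\item The characteristic polynomial of a motivated endomorphism of a finite sum $\bigoplus H^{i_a}(Y_a)$ has coefficients in $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stability under algebraic correspondences and exterior products is clear, and gives (1). The K\"unneth projectors are algebraic \cite{KM}, so (3) follows from (1) and the trace formula.

For (2), let $\SL_2\times\SL_2$ act on $H^*(Y\times Y)$. Rational upper triangular elements act by algebraic correspondences, and the long Weyl element acts by $\sw_{Y\times Y}$. So $g[\Delta_Y]$ is motivated for every rational $g$ in the big Bruhat cell. These $g$ are Zariski dense and the weights are bounded by $n$. Hence every element of $\SL_2(\Q)^2$ acts as a $\Q$-linear combination of them, with coefficients independent of $\ell$. Thus all of $\Q[\SL_2(\Q)]$ acts on $H^*(Y)$ by motivated correspondences. This algebra surjects onto $\prod_{s\le n}\operatorname{End}(\operatorname{Sym}^s\Q^2)$, so it produces the operators in (2).
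\end{proof}

If $\dim Y=2m+1$, we write $u(a,b)=\langle L^{-1}a,b\rangle$ for $a,b\in H^{2m+2}(Y)$. This form is symmetric.

\begin{lemma}\label{normal}
Every $f\in\cR$ equals $u(a,b)$ for algebraic classes $a,b$ on some variety $Y$ of dimension $2m+1\ge3$, with $L$ very ample. One can arrange that $(Y,L)$ has an involution $\sigma$ with $\sigma a=-a$ and $\sigma b=-b$.
\end{lemma}

\begin{proof}
Let $\dim Y=n$. For $j\ge|i-n|$ with $j\equiv i-n\pmod 2$, put $t=(n+j-i)/2$. On $H^i(Y)$, the operator $L^t\circ L^{-j}\circ L^t$ kills the isotypic components of highest weight less than $j$. On each of the others it is a nonzero rational multiple of $\sw$. So $\sw|_{H^i}$ is a rational combination of these operators. Hence $f$ is a sum of numbers $\langle L^{-j}a,b\rangle$ with $a,b\in H^{n+j}(Y)$ algebraic.

A term with $j=0$ is rational, and occurs as $u(a,b)$ on $\PP^1$. For $j\geq1$, let $H$ be the hyperplane class of $\PP^{j-1}$. On $Y\times\PP^{j-1}$ we have
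$$(L+H)\sum_{i=0}^{j-1}L^{j-1-i}(-H)^iL^{-j}a=a\times1.$$
So the term equals $(-1)^{j-1}u(a\times1,b\times1)$.

It remains to treat sums. If $\pi$ is a primitive algebraic class in the middle cohomology of a variety $T$, then $L^{-1}(a\times\pi)=L^{-1}a\times\pi$ on $Y\times T$. For any $Y'$ of dimension $n'$, the variety $Y'\times\PP^{n'}$ carries such a class $\pi_{Y'}=\sum_i(-L)^iH^{n'-i}$, and $\langle\pi_{Y'},\pi_{Y'}\rangle\neq0$. Taking $Y'=\PP^1$, we may assume that two given terms $u(a_1,b_1)$, $u(a_2,b_2)$ live on varieties $Y_1,Y_2$ of the same odd dimension $n$. Let $\epsilon_1,\epsilon_2$ be a rational orthogonal basis of the primitive middle cohomology of $(\PP^1)^4$. On $Y_1\times Y_2\times\PP^n\times(\PP^1)^4$ put
$$a=a_1\pi_{Y_2}\epsilon_1+a_2\pi_{Y_1}\epsilon_2,\qquad b=c_1b_1\pi_{Y_2}\epsilon_1+c_2b_2\pi_{Y_1}\epsilon_2 .$$
For suitable $c_1,c_2\in\Q^\times$ we get $u(a,b)=u(a_1,b_1)+u(a_2,b_2)$.

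Finally, multiply $Y$ by $\PP^1\times\PP^1$ and $a,b$ by $\pi_{\PP^1}$, let $\sigma$ exchange the two new factors, and rescale $L$ and $b$.
\end{proof}

\subsection{Discriminants of vanishing cohomology}

\subsubsection{} Let $P\subset\PP^r$ be a variety of dimension $2m+1$ and $P'$ a smooth hyperplane section. The \emph{vanishing cohomology} $V=\prod V_\ell$ is the orthogonal complement of $H^{2m}(P)$ in $H^{2m}(P')$. By hard Lefschetz, the form $\beta=(-1)^m\langle\ ,\ \rangle$ is nondegenerate on $V_\ell$. Its isometry class does not depend on $P'$, since the smooth sections form a connected family.

\begin{prop}\label{disc}
If $P\subset\PP^r$ admits a Lefschetz pencil, then the discriminant of $V$ lies in $\Q^\times\Omega^{\times2}$.
\end{prop}

\begin{proof}
Choose a pencil over a finite field $\F_q$, and let $U\subset\PP^1_{\F_q}$ parametrize its smooth members. After twisting by $m$, we have representations $\varrho_\ell:\pi_1(U)\to \mathrm O(V_\ell)$. By the Weil conjectures, their Frobenius polynomials are rational and independent of $\ell$.

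By the Picard--Lefschetz formula \cite[XV]{SGA7}, each inertia group acts through $\{1,s_\delta\}$, where $s_\delta$ is the reflection in a vector $\delta\in V_\ell$ with $\beta(\delta,\delta)=2$. This holds also for $p=2$. Since $\PP^1_k$ is simply connected, the geometric monodromy group is topologically generated by such reflections. It has no nonzero invariants in $V_\ell$ \cite[\S4.3, 6.2.12]{De2}, so the corresponding vectors $\delta$ span $V_\ell$.

Let $\theta:\mathrm O(V_\ell)\to\Q_\ell^\times/\Q_\ell^{\times2}$ be the spinor norm, normalized by $\theta(s_x)=\beta(x,x)/2$. It is trivial on the geometric monodromy group. Since its target has exponent $2$, the character $\theta\circ\varrho_\ell$ is trivial on $\pi_1(U_{\F_{q^2}})$ for every $\ell$.

Fix one prime $\ell_0$ and a basis $\delta_1,\dots,\delta_t$ of $V_{\ell_0}$ among the vectors above. Then $g=s_{\delta_1}\cdots s_{\delta_t}$ fixes no nonzero vector. Indeed, if $gx=x$ then $s_{\delta_1}x-x$ lies in the span of $\delta_2,\dots,\delta_t$, so $\beta(x,\delta_1)=0$. Continuing in this way gives $x\perp V_{\ell_0}$. By Chebotarev's theorem there is a closed point of $U_{\F_{q^2}}$ whose Frobenius $F$ satisfies $\det(1-\varrho_{\ell_0}(F))\neq0$. This determinant is a rational number $c$, and it is the same for all $\ell$.

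Zassenhaus's formula \cite{Za} says that $\theta(h)=\det((1+h)/2)$ whenever $1+h$ is invertible. Also $\theta(-1)=\det(\beta/2)$. Taking $h=-\varrho_\ell(F)$, we find that
$$1=\theta(\varrho_\ell(F))=c\det\beta\quad\text{in }\Q_\ell^\times/\Q_\ell^{\times2}$$
for every $\ell\neq p$.
\end{proof}

\subsubsection{} Let $Y$ have dimension $2m+1\geq3$, with $L=c_1(\cO(1))$ very ample. For a smooth connected subvariety $Z$ of dimension $m$, put
$$e_Z(T)=\sum_{j=0}^m(-1)^jT^{j+1}\int_ZL^jc_{m-j}(N_{Z/Y})\in\Z[T].$$
This polynomial has degree $m+1$ and vanishes at $0$.

\begin{prop}\label{gram}
Let $Z_1,\dots,Z_t\subset Y$ be disjoint smooth connected subvarieties of dimension $m$. For all large integers $d$,
$$\det\Big(\operatorname{diag}\big(e_{Z_i}(d)\big)-\big(u([Z_i],[Z_j])\big)_{i,j}\Big)\in\Q^\times\Omega^{\times2}.$$
\end{prop}

\begin{proof}
Let $Z=\bigsqcup Z_i$, and take $d$ such that $d>3$ and $\mathcal I_Z(d-3)$ is globally generated. The sections of $\mathcal I_Z(d)$ embed the blow-up $\tilde Y$ of $Y$ along $Z$ in a projective space.

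This embedding admits a Lefschetz pencil. The hyperplane sections that are singular at a point of the exceptional divisor form a set of codimension at least $2$. Away from $Z$, the linear system generates the $2$-jets at any point and the $1$-jets at any two points. So the sections with two singular points, or with a singularity that is not ordinary quadratic, also have codimension at least $2$. The same count applies to $Y$ embedded by $\cO(d)$.

A general section of $\mathcal I_Z(d)$ defines a smooth hypersurface $Y'\supset Z$ (cf.\ \cite{AK}). Indeed, along $Z$ its differential is a general section of the globally generated bundle $N_{Z/Y}^\vee(d)$, whose rank exceeds $\dim Z$. The corresponding hyperplane section $\tilde Y'$ of $\tilde Y$ is the blow-up of $Y'$ along $Z$.

Let $V$ and $\tilde V$ be the vanishing cohomologies of $Y'$ and $\tilde Y'$. Let $\zeta_i$ be the orthogonal projection of $[Z_i]\in H^{2m}(Y')$ to $V$. A class $x\in V_\ell$ orthogonal to all the $\zeta_i$ restricts to zero on $Z$. Its pullback to $\tilde Y'$ then lies in $\tilde V_\ell$, because $H^{2m}(\tilde Y)$ is spanned by classes from $Y$ and classes supported on the exceptional divisor. The blow-up formula gives $\dim\tilde V_\ell=\dim V_\ell-t$. Hence the $\zeta_i$ are independent in $V_\ell$, and their orthogonal complement is isometric to $\tilde V_\ell$. Proposition \ref{disc}, applied to $V$ and to $\tilde V$, now gives
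$$\det\big(\langle\zeta_i,\zeta_j\rangle\big)\in\Q^\times\Omega^{\times2}.$$

The projection of $[Z_i]$ to $H^{2m}(Y)$ is $(dL)^{-1}[Z_i]$. Therefore
$$d\langle\zeta_i,\zeta_j\rangle=d\,(Z_i\cdot Z_j)_{Y'}-u([Z_i],[Z_j]).$$
The first term is $0$ for $i\neq j$. For $i=j$ it is $e_{Z_i}(d)$, since $c(N_{Z_i/Y'})=c(N_{Z_i/Y})/(1+dL)$.
\end{proof}

\subsection{Rationality}

The next lemma is a form of Kleiman's smoothing of cycles \cite{Kl2}.

\begin{lemma}\label{smooth}
Let $a\in H^{2m+2}(Y)$ be algebraic, with $\langle a,L^m\rangle=0$. There are $\alpha,\gamma\in\Q^\times$ and $e\in\Z[T]$ with the following property. Every closed subset of $Y$ of dimension at most $m$ is disjoint from some smooth connected subvariety $Z$ with $[Z]=\alpha a+\gamma L^{m+1}$ and $e_Z=e$.
\end{lemma}

\begin{proof}
Some positive multiple $ca$ is the Chern character of an element of $K_0(Y)$. Write this element as $[\mathcal F]-\sum_{i=1}^r[\cO(-n_i)]$, with $\mathcal F$ a vector bundle of rank $r>m$. Put $\mathcal E=\mathcal F(n)$, where $n>n_i$ for all $i$ and $\mathcal E(-1)$ is globally generated. Then
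$$c_{m+1}(\mathcal E)=(-1)^mm!\,ca+\gamma_0L^{m+1},\qquad\gamma_0>0.$$

Let $A=\operatorname{Hom}(\cO^{r-m},\mathcal E)$, and let $\mathcal Z\subset A\times Y$ be the locus where the universal map is not injective. It is a fibre bundle over $Y$ with irreducible fibres, so it is irreducible, of codimension $m+1$.

The general fibre of $\mathcal Z\to A$ is smooth. To see this, note that the sections of $\mathcal E$ generate its $1$-jets. At a given point of $Y$, having corank at least $2$ is a condition of codimension at least $2m+4$. Having corank $1$ and a tangent space of dimension greater than $m$ is a condition of codimension $2m+2$. Both numbers exceed $\dim Y$.

So the general fibre is smooth of dimension $m$, with class $c_{m+1}(\mathcal E)$. It is nonempty since this class has positive degree. Over a dense open subset of $A$, take the Stein factorization. As $\mathcal Z$ is irreducible, the connected components of the fibres form one smooth family over a connected base. They therefore have the same class and the same polynomial $e_Z$. A general one misses a given subset of dimension at most $m$.
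\end{proof}

\begin{thm}\label{vanish}
Let $f\in\cR'$. If $\Sigma=\{\ell:f_\ell=0\}$ has positive upper density, then $f=0$.
\end{thm}

\begin{proof}
We may assume that $f\in\cR$, and write $f=u(a,b)$ as in Lemma \ref{normal}. The involution $\sigma$ shows that $a$ and $b$ are orthogonal to $L^m$. Apply Lemma \ref{smooth} to $a$ and to $b$. We obtain classes $z_1=\alpha_1a+\gamma_1L^{m+1}$ and $z_2=\alpha_2b+\gamma_2L^{m+1}$, and polynomials $e_1,e_2$. Put $u_i=u(z_i,z_i)$. Then $u(\sigma z_2,\sigma z_2)=u_2$, and
$$u(z_1,z_2)=\kappa+f',\qquad u(z_1,\sigma z_2)=\kappa-f',$$
where $\kappa=\gamma_1\gamma_2\deg Y\in\Q^\times$ and $f'=\alpha_1\alpha_2f$.

Given $n_1,n_2\ge1$, choose disjoint subvarieties as in Lemma \ref{smooth}, $n_1$ of class $z_1$ and $n_2$ of class $z_2$. Put $\lambda_i=e_i(d)/n_i$. The identity $\det(1-AB)=\det(1-BA)$ reduces the determinant in Proposition \ref{gram} to a $2\times2$ determinant, times a nonzero rational number. We may do the same with $\sigma z_2$ in place of $z_2$. We find that, for all large $d$, both elements
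$$D^\pm=(\lambda_1-u_1)(\lambda_2-u_2)-(\kappa\pm f')^2$$
lie in $\Q^\times\Omega^{\times2}$.

Let $\Gamma\subset\Q^\times/\Q^{\times2}$ be the group of classes which are squares at every $\ell\in\Sigma$. Since $D^+_\ell=D^-_\ell$ for $\ell\in\Sigma$, the square class of $D^+/D^-$ comes from $\Gamma$.

Let $S$ be a finite set of primes disjoint from $\Sigma\cup\{p\}$. We claim that
$$\Gamma\longrightarrow\prod_{\ell\in S}\Q_\ell^\times/\Q_\ell^{\times2}$$
is surjective. First, the pairs $(\lambda_1,\lambda_2)$ obtained above are dense in $\prod_{\ell\in S}(\Q_\ell^\times)^2$. Given a target, choose $d_0$ with each $e_i(d_0)$ nonzero and $S$-adically small. Next choose $n_i$ such that $e_i(d_0)/n_i$ is close to the target. Then choose a large integer $d$ which is $S$-adically close to $d_0$. Second, for $\ell\in S$ we have $(\kappa+f'_\ell)^2\neq(\kappa-f'_\ell)^2$. So $D^+_\ell/D^-_\ell$ is a nonconstant M\"obius function of $(\lambda_1-u_{1,\ell})(\lambda_2-u_{2,\ell})$, and it takes each square class on a nonempty open set of pairs. This proves the claim.

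A subgroup of $\Gamma$ of order $2^j$ defines a Galois extension of $\Q$ of degree $2^j$ in which every prime of $\Sigma$ splits. As $\Sigma$ has positive upper density, $\Gamma$ is finite. By the claim, $\Sigma$ then contains all but finitely many primes. Hence $\Gamma$ is trivial, and the claim shows that $\Sigma$ contains every $\ell\ne p$.
\end{proof}

\begin{cor}\label{rational}
An element of $\cR'$ which is a root of a nonzero polynomial in $\Q[T]$ lies in $\Q$.
\end{cor}

\begin{proof}
Let $f$ be such an element. For some irreducible factor $P$ of the polynomial, $P(f)$ vanishes on a set of positive upper density. So $P(f)=0$, and $P$ has a root in $\Q_\ell$ for every $\ell\neq p$. By Chebotarev's theorem $P$ is linear, because a transitive permutation group of degree greater than $1$ contains an element without fixed points.
\end{proof}

\section{Specialization at places of bad reduction}

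Let $K/\Q_p$ be finite, with Weil group $W_K$, and let $k$ be the residue field of $\bar K$. Fix an embedding $\bar K\subset\C$, so that a Betti class $\xi$ has $\ell$-adic components $\xi_\ell$. We write $W_\bullet$ for the filtration by Frobenius weights. We consider the following hypothesis.
\begin{itemize}
\item[(WM)] For every smooth projective variety $Y$ over a finite extension of $K$ and every $\ell\neq p$, the monodromy operator induces isomorphisms $N^j:\gr^W_{i+j}H^i(Y_{\bar K},\Q_\ell)\cong\gr^W_{i-j}H^i(Y_{\bar K},\Q_\ell)$.
\end{itemize}

\subsection{Lefschetz modules}

\subsubsection{}\label{module} Let $E$ be a finite dimensional representation of $\SL_2\times\SL_2$ over a field of characteristic $0$, with raising operators $L$ and $N$. Let $\Lambda$ be the lowering operator of the first factor. Let $d\in\operatorname{End}E$ have weight $(1,1)$, commute with $L$ and $N$, and satisfy $d^2=0$.

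Then $d$ is a highest weight vector. So there is an equivariant bilinear map $(x,y)\mapsto d_{x,y}$ on the two standard representations, with $d_{1,1}=d$. Here the indices $1$ and $2$ stand for the highest and lowest basis vectors. Conjugating $d^2=0$ gives $d_{x,y}^2=0$ for all $x,y$. Hence
$$d_{x,y}d_{x',y'}+d_{x',y'}d_{x,y}=\det(x,x')\det(y,y')\,\Delta$$
for an operator $\Delta$ commuting with $\SL_2\times\SL_2$ and with $d$. The complex $E$ is acyclic on the summand where $\Delta$ is invertible.

For $j\geq0$, the quotient $E/\ker L^j$ is again such a module, once we add $j$ to the first weight. We call a bigraded $(L,N)$-module \emph{Lefschetz} if it comes from a representation of $\SL_2\times\SL_2$.

In Hodge theory the conclusion of the next lemma follows from positivity \cite{GN}. The idea of deducing nondegeneracy from the weight-monodromy conjecture for linear sections is due to M.~Saito \cite{MS}.

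\begin{lemma}\label{laplace}
Suppose that the cohomology of $E/\ker L^j$ is Lefschetz for every $j\ge0$. Then $d$ and $\Delta$ vanish on the generalized kernel of $\Delta$.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is nilpotent, and must show that $d=0$. If not, let $j$ be maximal with $L^jd\neq0$. Put $\bar E=E/\ker L^j$, graded by the shifted first weight. On $\bar E$ we have $d\neq0$ and $Ld=dL=0$. So the only components of $d_{1,y}$ that can be nonzero are
$$\bar E^{-1}\xrightarrow{\ \alpha_y\ }\bar E^0\xrightarrow{\ \beta_y\ }\bar E^1.$$
We have $\beta_y\alpha_{y'}=\det(y,y')D$, where $D=\beta_1\alpha_2$ commutes with the second $\SL_2$.

\emph{Step 1: $L^{-1}D$ is nilpotent on $\bar E^{-1}$.} It vanishes on $L\bar E^{-3}$. A complement to $L\bar E^{-3}$ is given by the vectors $x\in E$ of first weight $-j-1$ with $\Lambda x=0$. For such $x$, the vector $d_{1,y}x$ has weight $-j$ and is killed by $L^{j+1}$, hence by $\Lambda$. Since $[\Lambda,d_{1,y}]=d_{2,y}$, we get $d_{2,y}x=0$, and then
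$$\Lambda d_{1,1}d_{1,2}x=d_{2,1}d_{1,2}x=-\Delta x.$$
Thus $d_{1,1}d_{1,2}x+L\Delta x/(j+1)$ has weight $1-j$ and is killed by $\Lambda$, hence by $L^j$. So $L^{-1}D=-\Delta/(j+1)$ on this complement.

\emph{Step 2: $\ker D=\ker\alpha_1$.} Let $B=\sum_y\alpha_y(\ker D)$. It is stable under the second $\SL_2$, is generated by $\alpha_1(\ker D)$, and lies in $\ker\beta_1$. The map $B\to\ker\beta_1/\im\alpha_1$ preserves weights and commutes with $N$. Its target is a representation of the second $\SL_2$ by hypothesis, so the map is equivariant. It kills the generators, and hence $B\subset\im\alpha_1$.

Now $\alpha_1$ identifies $\im\alpha_1$ with $\bar E^{-1}/\ker\alpha_1$, raising the second weight by $1$. This quotient is a representation of the second $\SL_2$, because $\ker\alpha_1$ is one by hypothesis. If $B\neq0$, then $B$ contains a nonzero vector of weight $-i$ killed by $N^{i+1}$, for some $i\geq0$. It comes from a vector of weight $-i-1$ in the quotient, where $N^{i+1}$ is injective. So $B=0$, as required.

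\emph{Step 3.} By hypothesis $L:\ker\alpha_1\to\bar E^1/\im\beta_1$ is bijective. Since $\im D\subset\im\beta_1$, Step 2 shows that the kernel and the image of $L^{-1}D$ meet in $0$. By Step 1, $D=0$. Hence $\alpha_1=0$, and the bijection forces $\beta_1=0$. This contradicts $d\neq0$ on $\bar E$.
\end{proof}

\subsection{Semistable models}

\subsubsection{}\label{RZ} Let $K'/K$ be finite. Let $\cY$ be a projective strictly semistable $\cO_{K'}$-scheme, with connected geometric generic fibre $Y$ of dimension $n$. Let $L$ be the class of a relatively very ample line bundle. Write $Y^{(j)}$ for the disjoint union of the $(j+1)$-fold intersections of components of $\cY_k$. We use the weight spectral sequence
$$E_1^{a,b}=\bigoplus_{i\ge\max(0,-a)}H^{b-2i}(Y^{(a+2i)},\Q_\ell)\Longrightarrow H^{a+b}(Y,\Q_\ell),$$
which has the following properties \cite{RZ}, \cite[\S2]{TS}.
\begin{itemize}
\item[(a)] We have $E_2^{a,b}=\gr_b^WH^{a+b}(Y,\Q_\ell)$. The differential $d$ on $E_1$ is a signed sum of restriction and Gysin maps. It commutes with $L$, and with the map $N:E_1^{a,b}\to E_1^{a+2,b-2}$ which is the identity (up to sign) on common summands. These induce the Lefschetz and monodromy operators on $E_2$.
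\item[(b)] A class $x\in H^b(Y^{(0)},\Q_\ell)\subset E_1^{0,b}$ with $dx=0$ is the restriction of some $\tilde x\in H^b(\cY_k,\Q_\ell)$. The specialization $\mathrm{sp}(\tilde x)\in H^b(Y,\Q_\ell)$ lies in $W_b$, with image $[x]$ in $E_2^{0,b}$.
\item[(c)] An algebraic self-correspondence of degree $0$ of $\cY_{K'}$ acts on the spectral sequence. On $E_1$ it acts by algebraic correspondences which do not depend on $\ell$.
\end{itemize}
The space $E_1$ is a module as in \ref{module}, with $E_1^{a,b}$ of weight $(a+b-n,a)$. The kernel of $N$ on $E_1^{0,b}$ is $H^b(Y^{(0)},\Q_\ell)$.

\begin{prop}\label{harmonic}
Assume \textup{(WM)}. There is a projector $\Pi$ on $E_1$, commuting with $d$ and with $\SL_2\times\SL_2$, such that $d=0$ on $\im\Pi$ and $\ker\Pi$ is acyclic. It is an $\cR'$-linear combination of motivated correspondences.
\end{prop}

\begin{proof}
Let $0\leq j\leq n$. After an unramified extension of $K'$, choose a linear section $\cY'\subset\cY$ of codimension $j$ that is transversal to all strata. It is strictly semistable. Restriction and Gysin maps on the strata give maps $i^*:E_1\to E_1'$ and $i_*:E_1'\to E_1$. They commute with $d$, $L$ and $N$, and $i_*i^*=L^j$.

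Weak and hard Lefschetz on the strata give $\ker i^*=\ker L^j$. By duality, $\im i_*=\im L^j$. Hence $E_1'=\im i^*\oplus\ker i_*$, and $E_1/\ker L^j$ is a direct summand of $E_1'$. Its cohomology is Lefschetz, by hard Lefschetz and (WM) for the generic fibre of $\cY'$. For $j>n$ the quotient is zero.

By Lemma \ref{laplace}, the projector $\Pi$ onto the generalized kernel of $\Delta$ has the stated properties, and $\Delta\Pi=0$. Its rank is the total Betti number $b$ of $Y$, for every $\ell$.

The operator $d_{2,2}$ is, up to sign, the conjugate of $d$ by the long Weyl element. So $\Delta$ is motivated by Lemma \ref{formal}. Its characteristic polynomial is $T^bP(T)$, with $P\in\cR[T]$ and $P(0)\in\Omega^\times$. Then $\Pi=P(\Delta)/P(0)$.
\end{proof}

\subsubsection{} Call a class $\eta\in H^{2r}(Y(\C),\Q)$ \emph{special} if there is an $\cR'$-linear combination $x\in H^{2r}(Y^{(0)})$ of motivated classes, with $dx=0$, such that each $\eta_\ell$ lies in $W_{2r}$ and has image $[x_\ell]$ in $E_2^{0,2r}$.

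\begin{lemma}\label{special}
Assume \textup{(WM)}. The class $1$ is special. Special classes are stable under $\sw_Y$, under products with algebraic classes defined over $K'$, and under algebraic self-correspondences of degree $0$ defined over $K'$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $x$ represent $\eta$. We have $\im\Pi\cong\gr^WH^*(Y,\Q_\ell)$ as graded $(L,N)$-modules. So $\sw\Pi x$ represents $\sw_Y\eta$.

Since $\cY$ is regular, an algebraic class on $\cY_{K'}$ is a component of the Chern character of an element of $K_0(\cY)_\Q$. It is therefore the specialization of a class on $\cY_k$ whose restriction to $Y^{(0)}$ is algebraic. As $\mathrm{sp}$ is multiplicative, (b) gives stability under products.

By (c), a correspondence sends $x$ to a cocycle $x'\in E_1^{0,2r}$, again an $\cR'$-linear combination of motivated classes. Its class is killed by $N$, because the correspondence commutes with monodromy. So $N\Pi x'=0$, and $\Pi x'\in H^{2r}(Y^{(0)})$ represents the image of $\eta$.
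\end{proof}

\begin{prop}\label{specialize}
Assume \textup{(WM)}. Every motivated class on a smooth projective $\bar K$-scheme $X$ is a sum of classes $g_*\eta$, where $Y$ is as in \ref{RZ}, $g:Y\to X$ is a morphism, and $\eta$ is special.
\end{prop}

\begin{proof}
By definition \cite[\S2.1]{An1}, a motivated class is a sum of classes $h_*(\alpha\cup L_P^{-j}\beta)$. Here $(P,L_P)$ is a connected polarized variety of dimension $n$, $h:P\to X$ is a morphism, $j\geq0$, and $\alpha$ and $\beta\in H^{n+j}(P)$ are algebraic. By \cite[Theorem 6.5]{dJ} there is an alteration $f:Y\to P$, with $Y$ as in \ref{RZ} and all the data defined over $K'$. By the projection formula and Lemma \ref{special}, it suffices to write $L_P^{-j}\beta$ as the direct image of a special class.

Consider the operator
$$T=\sw_Y\circ f^*L_P^jf_*$$
on the space of Hodge classes in $H^{n-j}(Y(\C),\Q)$. It preserves special classes by Lemma \ref{special}, since $f^*L_P^jf_*=(f^*L_P)^j\cup f^*f_*$. It is self-adjoint for the form $\langle x,\sw_Y^{-1}x'\rangle$, which is definite by the Hodge--Riemann relations. So $T$ is semisimple.

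Put $y=f^*L_P^{-j}\beta/\deg f$. Then $Ty=\sw_Yf^*\beta$ is special. By semisimplicity there is a polynomial $R\in\Q[t]$ such that $y'=R(T)Ty$ satisfies $T(y-y')=0$. The class $y'$ is special. Since $\ker T\subset\ker f_*$, we have $f_*y'=f_*y=L_P^{-j}\beta$.
\end{proof}

\subsection{Traces of Weil group elements}

\subsubsection{} Let $\DA(-)$ denote constructible \'etale motives with $\Q$-coefficients, $h(-)$ the cohomological motive, and $R_\ell$ the $\ell$-adic realization. We use the nearby motive \cite[\S\S10--11]{Ay}, \cite[\S3]{AGV}, \cite[\S4]{BGV}. It is an exact tensor functor $\Psi:\DA(\bar K)\to\DA(k)$ with the following properties.
\begin{itemize}
\item[($\Psi$1)] For each $\ell\ne p$ there is an isomorphism of tensor functors $R_\ell\Psi\cong R_\ell$.
\item[($\Psi$2)] For $\cY$ as in \ref{RZ}, there is a morphism $h(\cY_k)\to\Psi h(Y)$ which realizes to $\mathrm{sp}$ for every $\ell\neq p$.
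\item[($\Psi$3)] For $X$ smooth and projective over $K$ and $w\in W_K$, there is an automorphism $\tilde w$ of $\Psi h(X_{\bar K})$ whose realizations preserve $W_\bullet$ and agree with $w$ on $\gr^W$.
\end{itemize}

We recall why ($\Psi$3) holds. The category of rigid analytic motives over the completion of $\bar K$ is canonically the category of modules over an algebra $A\cong\operatorname{Sym}(\one(-1)[-1])$ in $\DA(k)$. The functor $\Psi$ is analytification followed by base change along an augmentation $A\to\one$. The augmentation is unique up to homotopy, since $\operatorname{Hom}(\one(-1)[-1],\one)=k^\times\otimes\Q=0$. So $\Psi w^*\cong\bar w^*\Psi$, where $\bar w$ is the automorphism of $k$ induced by $w$. As $\bar w$ is a power of Frobenius, relative Frobenius gives $\bar w^*\cong\mathrm{id}$. The resulting isomorphism $\Psi w^*\cong\Psi$ defines $\tilde w$.

The realization of this isomorphism agrees with transport of structure on the free $A$-modules generated by Chow motives over $k$. These modules generate the heart of a bounded weight structure \cite{BGV}. A weight tower descends to a finite extension of $K$, so it induces $W_\bullet$ on cohomology by the Weil conjectures. Hence $R_\ell\tilde w$ and $w$ agree on $\gr^W$.

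\begin{prop}\label{traces}
Let $X=X_1\times\dots\times X_t$ be a product of smooth projective $K$-schemes of pure dimension. Let $w_1,\dots,w_t\in W_K$, and let $\xi$ be a motivated self-correspondence of degree $0$ of $X_{\bar K}$. Define $\tau\in\Omega$ by
$$\tau_\ell=\sum_i(-1)^i\tr\big((w_1\otimes\dots\otimes w_t)\circ\xi_\ell\mid H^i(X_{\bar K},\Q_\ell)\big).$$
\begin{enumerate}
\item If $\xi$ is algebraic, then $\tau\in\Q$.
\item If \textup{(WM)} holds, then $\tau\in\cR'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n=\dim X$. Since $\Psi$ is a tensor functor, $\tilde w=\tilde w_1\otimes\dots\otimes\tilde w_t$ acts on $M=\Psi h(X_{\bar K})$. Consider
$$b:\Psi h(X_{\bar K}\times X_{\bar K})(n)[2n]\cong M\otimes M^\vee\xrightarrow{\tilde w\otimes1}M\otimes M^\vee\to\one .$$
Its realization $b_\ell$ sends a correspondence to the alternating trace of its composite with $\tilde w$. By ($\Psi$3), $b_\ell$ kills the correspondences that lower weights. The correspondence $\xi_\ell$ commutes with an open subgroup of the Galois group, so it preserves $W_\bullet$. Hence $b_\ell(\xi_\ell)=\tau_\ell$.

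If $\xi$ is algebraic, it comes from a morphism $\one\to h(X_{\bar K}\times X_{\bar K})(n)[2n]$. Then $\tau=b\circ\Psi(\xi)\in\operatorname{End}(\one)=\Q$.

For (2), by Proposition \ref{specialize} it suffices to show that $(b_\ell(g_*\eta_\ell))_\ell\in\cR'$ when $\eta\in H^{2r}(Y)$ is special. Let $x$ represent $\eta$. Composing $b\circ\Psi(g_*)$ with the map in ($\Psi$2) gives an element
$$c\in\operatorname{Hom}\big(h(\cY_k)(r)[2r],\one\big)=\mathrm{CH}_r(\cY_k)_\Q .$$
It is the direct image of a cycle $c'$ on $Y^{(0)}$. By \ref{RZ}(b), $\eta_\ell$ and $\mathrm{sp}(\tilde x_\ell)$ differ by a class of lower weight. So $b_\ell(g_*\eta_\ell)=\langle x_\ell,[c']\rangle$ for every $\ell$, and $\langle x,[c']\rangle\in\cR'$.
\end{proof}

\section{Weil--Deligne representations}

\subsection{Invariants of tuples}

\subsubsection{}\label{group} Let $X$ be smooth and projective of pure dimension over a subfield of $\C$. Put $V^i=H^i(X(\C),\Q)$. The group $\prod_i\GL(V^i)\times\mathbb G_m$ acts on each $H^i(X^j(\C),\Q)(r)$, and acts on $\Q(1)$ by the projection $\nu$ to $\mathbb G_m$. By definition, $\bG$ is the subgroup fixing the Galois invariant motivated classes.

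By \cite[\S4]{An1}, $\bG$ is reductive, and these classes are exactly its invariants. If $X$ satisfies the Lefschetz standard conjecture, the same holds for $\bG^{\mathrm{alg}}$ and algebraic classes. In this section $G$ denotes either group. It acts on $G^t$ by simultaneous conjugation.

\begin{lemma}\label{invariants}
\begin{enumerate}
\item The ring $\Q[G^t]^G$ is spanned by the functions
$$(g_1,\dots,g_t)\mapsto\nu(g_1)^{r_1}\cdots\nu(g_t)^{r_t}\sum_i(-1)^i\tr\big((g_1\otimes\dots\otimes g_t)\circ\xi\mid H^i\big),$$
where $\xi$ is a $G$-invariant self-correspondence of degree $0$ of a product $X^{j_1}\times\dots\times X^{j_t}$.
\item Let $W$ be a group, and let $\rho_\ell:W\to G(\Q_\ell)$ be a homomorphism for each $\ell\neq p$. Suppose that for each $w\in W$ one nonzero polynomial in $\Q[T]$ kills the eigenvalues of all the $\rho_\ell(w)$ on $\bigoplus V^i\oplus\Q(1)$. Then for $\phi\in\Q[G^t]^G$ and $w_1,\dots,w_t\in W$, the element $(\phi(\rho_\ell(w_1),\dots,\rho_\ell(w_t)))_\ell$ of $\Omega$ is integral over $\Q$.
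\end{enumerate}
\end{lemma}

\begin{proof}
The matrix coefficients of the representations $H^i(X^j)(r)$ span $\Q[G]$. Taking $G$-invariants is exact, and (1) follows.

For (2), embed $G$ in $\GL_n=\GL(\bigoplus V^i\oplus\Q(1))$. By Vinberg's theorem \cite{Vi}, $\Q[G^t]^G$ is finite over $\Q[\GL_n^t]^{\GL_n}$. The latter ring is generated by traces of words in the $g_i^{\pm1}$. The values of these traces are integral over $\Q$ by hypothesis.
\end{proof}

\subsection{Pure representations}

\subsubsection{} Let $K/\Q_p$ be finite, with residue field $\F_q$. Let $\alpha:W_K\to\Z$ send an arithmetic Frobenius to $1$. A Weil--Deligne representation in $G_\C$ is a pair $(r,N)$. Here $r:W_K\to G(\C)$ is a homomorphism with open kernel, and $N$ belongs to
$$\mathfrak n_r=\{N\in\operatorname{Lie}G_\C:\operatorname{Ad}r(w)N=q^{\alpha(w)}N\text{ for all }w\in W_K\}.$$
We call $(r,N)$ \emph{pure} if the Frobenius weights are integers and $N^j:\gr_{i+j}^WV^i_\C\to\gr^W_{i-j}V^i_\C$ is bijective for all $i$ and $j\geq0$.

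\begin{prop}\label{conjugate}
Let $\rho_\ell$ and $\rho_{\ell'}$ be continuous $G$-valued representations of $W_K$, with $\ell,\ell'\ne p$. Fix isomorphisms $\iota:\bar\Q_\ell\cong\C$ and $\iota':\bar\Q_{\ell'}\cong\C$. Suppose that the associated Frobenius semisimple Weil--Deligne representations $(r,N)$ and $(r',N')$ are pure. Let $w_1,\dots,w_t$ generate $W_K/(\ker r\cap\ker r')$. If
$$\iota\,\phi(\rho_\ell(w_1),\dots,\rho_\ell(w_t))=\iota'\phi(\rho_{\ell'}(w_1),\dots,\rho_{\ell'}(w_t))$$
for all $\phi\in\Q[G^t]^G$, then $(r,N)$ and $(r',N')$ are conjugate under $G(\C)$.
\end{prop}

\begin{proof}
We have $\iota\rho_\ell(w)=r(w)u^{\alpha(w)}\exp(c(w)N)$, where $c(w)$ is a scalar and $u$ is a unipotent element centralizing $r$ and $N$ \cite[\S8]{De1}. Some power of $r(\mathrm{Frob})$ centralizes $r$ and $u$, and multiplies $N$ by a nontrivial power of $q$. The Zariski closure of $r(W_K)$ is reductive, so its centralizer $Z$ is reductive. Hence $1$ lies in the closure of the $Z$-conjugacy class of $u$. It follows that invariant functions take the same values on $(\iota\rho_\ell(w_i))_i$ and on $(r(w_i))_i$. The same holds for $r'$.

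The orbit of a tuple which generates a reductive subgroup is closed \cite[Theorem 3.6]{Ri}, and invariants separate closed orbits. So we may assume that $r=r'$.

The rest is the standard uniqueness of a pure monodromy operator (cf.\ \cite[Lemma 1.4]{TY} for $\GL_n$). The adjoint representation is a direct summand of $\bigoplus\operatorname{End}V^i_\C\oplus\C$, so it is pure of weight $0$. Thus $\operatorname{ad}N$ maps its weight $0$ part onto its weight $-2$ part. As $W_K$ acts semisimply, $\operatorname{ad}N:\operatorname{Lie}Z\to\mathfrak n_r$ is surjective. So the $Z$-orbit of $N$ is open in the vector space $\mathfrak n_r$. The same is true for $N'$, and the two orbits coincide.
\end{proof}

\section{Independence of $\ell$}

\subsection{Places of large residue characteristic}

\subsubsection{} Let $\mathcal X\to S$ be as in Theorem \ref{families}, and extend $\rE\subset\C$ to an embedding of $\rE(S)$. Let $\bG$ be the group of the generic fibre $X$. We have representations $\rho_\ell:\pi_1(S)\to\bG(\Q_\ell)$. The system attached to a point $s$ is their pullback along $s$.

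Choose a smooth compactification of $S$ whose boundary has strict normal crossings. For $M$ sufficiently divisible, it extends to a smooth proper scheme $\bar{\mathcal S}$ over $\cO_\rE[1/M]$, with relative strict normal crossings boundary and interior $\mathcal S$. We may also assume that $\mathcal X$ extends to a smooth projective family over $\mathcal S$. Then $\rho_\ell$ factors through $\pi_1(\mathcal S[1/\ell])$.

\begin{prop}\label{interior}
There is a dense open subscheme $\mathcal U\subset\mathcal S$ with the following property. For every finite field $\F_q$, every $x\in\mathcal U(\F_q)$ and every $\phi\in\Q[\bG]^\bG$, the number $\phi(\rho_\ell(\mathrm{Frob}_x))$ is rational and independent of $\ell\nmid q$.
\end{prop}

\begin{proof}
The algebra $\Q[\bG]^\bG$ is finitely generated. So it suffices to treat one function $\phi$, attached to a motivated correspondence $\xi$ as in Lemma \ref{invariants}(1).

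The class $\xi$ is built from finitely many polarized varieties, morphisms and cycles, defined over a finite extension of $\rE(S)$. These spread out to smooth projective families and flat cycles over a finite \'etale cover of some dense open subscheme $\mathcal U$. Cycle classes and the operators $L^{-j}$ are compatible with specialization. So at a geometric point over $x$, the classes $\xi_\ell$ specialize to the components of one motivated class in the sense of \S2.

Frobenius acts on this fibre by an algebraic correspondence. Hence the element $(\phi(\rho_\ell(\mathrm{Frob}_x)))_\ell$ lies in $\cR$, by Lemma \ref{formal}. It is integral over $\Q$ by the Weil conjectures and Lemma \ref{invariants}(2). It is therefore rational by Corollary \ref{rational}.
\end{proof}

Taking $S=\operatorname{Spec}\rE$ proves Theorem \ref{main}(1).

\begin{proof}[Proof of Theorem \ref{families}]
We pass to equal characteristic along a curve, by the method of \cite[\S3.2, \S4.2]{KZ2}. Enlarge $M$ so that $\mathcal U$ is dense in every fibre of $\mathcal S$. Let $K=\rE'_v$, with uniformizer $\pi$ and residue field $\kappa$.

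The point $s$ extends to an $\cO_K$-point of $\bar{\mathcal S}$. On a neighbourhood $\mathcal W\subset\bar{\mathcal S}_{\cO_K}$ of its reduction, choose \'etale coordinates $x_1,\dots,x_n$ in which the boundary is $x_1\cdots x_m=0$. Write $x_i(s)=a_i\pi^{m_i}$, with $a_i\in\cO_K^\times$ for $i\leq m$ and $m_i=0$ for $i>m$. For polynomials $g_i\in\cO_K[z]$, consider the map
$$\operatorname{Spec}\cO_K[z]\to\mathbb A^n_{\cO_K},\qquad x_i\mapsto z^{m_i}\big(a_i+(z-\pi)g_i(z)\big).$$
As the $g_i$ vary, the resulting $\kappa(z)$-points are Zariski dense in $\mathbb A^n_\kappa$. Choose the $g_i$ so that this point avoids the closure of the image of $\mathcal W_\kappa\setminus\mathcal U_\kappa$.

Let $\mathcal C$ be the pullback of $\mathcal W$. It is \'etale over $\cO_K[z]$, and it has a section over $z=\pi$ which maps to $s$. Let $c$ be the closed point of this section. After shrinking $\mathcal C$ around $c$, the scheme $\mathcal C[1/z]$ maps to $\mathcal S$, the curve $C=\mathcal C_\kappa$ is connected, and a dense open subset of $C$ maps to $\mathcal U$.

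Let $\mathcal C^h$ be the henselization at $c$. The tame Galois groups of $K$ and of $\kappa((z))$ both map isomorphically to $\pi_1(\mathcal C^h[1/z])$, compatibly with inertia and Frobenius \cite[\S4.2]{KZ2}. So the local representation of $\mathcal X_s$ at $v$ is identified with the local representation of $\rho_\ell|_C$ at $c$. In particular it is pure, by \cite[1.8.4]{De2}.

Let $\vartheta$ be any representation of $\bG_\C$. By Proposition \ref{interior}, the sheaves $\vartheta\circ\rho_\ell$ on a dense open subset of $C$ have the same Frobenius polynomials for all $(\ell,\iota)$. By \cite[Theorem 9.8]{De1}, they then have the same traces on the Weil group at $c$. So inertia acts unipotently for every $\ell\neq p$, and the Weil representations $r$ are unramified. The characters of the $\vartheta$ span $\C[\bG]^\bG$. We conclude by Proposition \ref{conjugate}, with $t=1$ and $w_1$ a Frobenius element.
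\end{proof}

\subsection{Arbitrary places}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $K=\rE_v$, and choose an embedding $\bar K\subset\C$ extending $\rE\subset\C$. Let $w_1,\dots,w_t\in W_K$ and $\phi\in\Q[\bG^t]^\bG$. Put
$$f=\big(\phi(\rho_\ell(w_1),\dots,\rho_\ell(w_t))\big)_{\ell\neq p}\in\Omega.$$
By Lemma \ref{invariants}(1) and Proposition \ref{traces}(2), we have $f\in\cR'$.

The cohomology of $X$ embeds in that of a semistable alteration of its components, over a finite extension of $K$. For $w\in W_K$, the eigenvalues of a fixed power of $w$ therefore occur on the $E_1$-terms in \ref{RZ}. By the Weil conjectures they are roots of one rational polynomial. So $f$ is integral over $\Q$ by Lemma \ref{invariants}(2), and $f\in\Q$ by Corollary \ref{rational}.

The Weil--Deligne representations are pure by (WM). For any two of them, the group $W_K/(\ker r\cap\ker r')$ is finitely generated. Proposition \ref{conjugate} shows that they are conjugate.
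\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
Argue in the same way with $\bG^{\mathrm{alg}}$. The correspondences $\xi$ are now algebraic, so $f\in\Q$ by Proposition \ref{traces}(1). Purity is needed only for $X$.

Both hypotheses are stable under products. The Lefschetz standard conjecture holds for curves, surfaces, abelian varieties and complete intersections \cite{Kl1}. The weight-monodromy conjecture holds for them by \cite[IX]{SGA7}, by \cite{RZ} with \cite{dJ}, and by \cite[Theorem 9.6]{Sch1}.
\end{proof}

\subsection{Applications}

\begin{cor}
Let $\mathcal M$ be an Andr\'e motive over $\rE$ with coefficients in a number field $F$. For all but finitely many $v$, the characteristic polynomial of $\mathrm{Frob}_v$ on the $\lambda$-adic realization of $\mathcal M$ lies in $F[T]$ and is the same for all $\lambda$ prime to $v$.
\end{cor}

\begin{proof}
The motive $\mathcal M$ corresponds to a representation of $\bG_F$, for the group $\bG$ of a suitable $X$. Apply Theorem \ref{main}(1).
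\end{proof}

\begin{cor}
Suppose that all Hodge classes on the powers of $X$ are motivated. After a finite extension of $\rE$, the system $(\rho_\ell)$ takes values in the Mumford--Tate group, and it is compatible at all but finitely many places. It is compatible at every place where \textup{(WM)} holds.
\end{cor}

\begin{proof}
The Mumford--Tate group is the stabilizer of finitely many Hodge classes. These are motivated, so they become Galois invariant over a finite extension of $\rE$. The Mumford--Tate group then equals $\bG$, and Theorem \ref{main} applies.
\end{proof}

\end{document}
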